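\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\dtv}{d_{\rm TV}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\hull}{\mathrm{hull}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ent}{\mathsf{h}}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}

\title{Near-optimal inverse approximate uniform generation\\ for DNF formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We are given uniformly random satisfying assignments of an unknown $s$-term DNF
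formula over $n$ variables, and must construct a sampler whose output is
$\eps$-close to their distribution. De, Diakonikolas and Servedio solved this
problem with $n^{O(\log(s/\eps))}$ time and examples.

\medskip
\noindent{\bf Positive results:} We remove the accuracy parameter from the
exponent. Our algorithm runs in time $n^{\log_2 s}\cdot\poly(n,s)/\eps^2$, draws
$\widetilde O(s\log n/\eps^2)$ examples, and returns a DNF with
$O(s\log(1/\eps))$ terms along with the sampler. The same bounds follow for PAC
learning DNF under the uniform distribution, where Verbeurgt's algorithm takes
time $n^{O(\log(s/\eps))}$. The main tool is an entropy inequality for the
smallest subcube containing a few random points of an arbitrary subset of the
hypercube.

\medskip
\noindent{\bf Negative results:} For statistical query algorithms, both exponents
are optimal simultaneously. In a broad range of parameters we show that the
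statistical query cost of the problem is $(n^{\log_2 s}/\eps^2)^{1\pm o(1)}$.
\end{abstract}

\section{Introduction}

An approximate uniform generation algorithm turns a Boolean function into random
satisfying assignments. De, Diakonikolas and Servedio~\cite{DDS} introduced the
inverse problem. Here the function $f$ is an unknown member of a known class, the
input is a sequence of independent uniform draws from $f^{-1}(1)$, and the output
must be a sampler for a distribution within total variation distance $\eps$ of
the uniform distribution on $f^{-1}(1)$. Error is thus measured relative to
$|f^{-1}(1)|$, which may be an exponentially small part of the cube, and no
negative example is ever seen.

The two main algorithmic results of~\cite{DDS} are a polynomial-time algorithm for
halfspaces and an $n^{O(\log(s/\eps))}$-time algorithm for $s$-term DNF formulas.
This paper concerns the second. There is a familiar obstacle to improving on
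$n^{O(\log s)}$, since every function of $\log s$ variables is an $s$-term DNF.
That obstacle does not account for the factor $n^{O(\log(1/\eps))}$, nor for the
quasipolynomial number of examples and the quasipolynomial size of the sampler.
We show that all three can be avoided.

\subsection{Relation to earlier work and other problems.}

To our knowledge the bound of~\cite{DDS} has remained the best one for general
DNF formulas; see the discussions in~\cite{CM,ANPS}. It has the same form as
Verbeurgt's bound~\cite{Ver} for learning DNF with additive error from uniform
labeled examples. Valiant~\cite{Val} lowered the constant in Verbeurgt's exponent
by fast matrix multiplication, but that exponent is still proportional to
$\log(s/\eps)$.

Polynomial dependence on $1/\eps$ was known in special cases. Ehrenfeucht and
Haussler~\cite{EH} obtained it for PAC learning decision trees. Chen and
Moitra~\cite{CM} learn mixtures of $s$ subcubes, which include the distributions
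given by DNFs with $s$ \emph{disjoint} terms, in time
$s^{O(s^3)}n^{O(\log s)}\poly(1/\eps)$. Li\'skiewicz, Lutter and
Reischuk~\cite{LLR} give an efficient proper learner from satisfying assignments
when $s$ is fixed. With membership queries, Alman, Nadimpalli, Patel and
Servedio~\cite{ANPS} learn DNFs whose terms all have the same length, under any
distribution, in time $\mathrm{quasipoly}(n,s)\cdot\poly(1/\eps)$ and with
$O(s\log(1/\eps))$ terms. Other work on the model treats continuous
domains~\cite{CDS}, reductions to offline learning~\cite{KLZ}, and relative-error
testing of DNF with queries~\cite{CPPS}.

\subsection{Our results.}

All logarithms written $\log$ are to base $2$.

\medskip
\noindent{\bf Positive results.} Our main result is the following; see
Theorem~\ref{thm:main} for the precise statement.

\begin{theorem}[Informal statement]\label{thm:informal}
Inverse approximate uniform generation for $s$-term DNF formulas can be done in
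time $n^{\log s}\cdot\poly(n,s)/\eps^2$ from $\widetilde O(s\log n/\eps^2)$
examples. The algorithm also outputs a DNF with $O(s\log(1/\eps))$ terms that
differs from $f$ on at most $\eps|f^{-1}(1)|$ points.
\end{theorem}

For example, if $s=\mathrm{polylog}(n)$ and $\eps=1/n$, the running time falls
from $n^{O(\log n)}$ to $n^{O(\log\log n)}$. If $1/\eps\le\poly(s)$, the exponent
of the running time falls by a constant factor, while the number of examples and
the size of the sampler become polynomial. The theorem also removes $\eps$ from
the exponent for uniform-distribution PAC learning of DNF
(Corollary~\ref{cor:pac}); for large $\eps$, the algorithm of~\cite{Val} remains
faster at that task.

We start from an idea of~\cite{DDS}: if $O(\log n)$ examples happen to come from
one term, the literals that they share reveal that term. For a term of probability
$\eps/s$ this happens with probability $n^{-\Theta(\log(s/\eps))}$. It is natural
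to discard the examples that are already explained, so that some term accounts for
a $1/s$ fraction of the rest. The difficulty is that the remaining examples are
not uniform on that term. They lie in a small subset $A$ of it, and share literals
that the term does not contain. We prove that, \emph{whatever the set $A$ is},
$\log n+O(1)$ random points of $A$ are reasonably likely to span a subcube about
as large as $A$. The opposite face of the term is then equally large, so one
further example has a reasonable chance of landing there. That example removes all
the spurious literals at once.

\medskip
\noindent{\bf Negative results.} The \emph{cost} of a statistical query (SQ)
algorithm charges each query the number of examples needed to answer it by
averaging (see Section~\ref{sec:prelim}). The algorithm of
Theorem~\ref{thm:informal} inspects individual examples, so we also give an SQ
version of it. This yields matching bounds within one model.

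\begin{theorem}\label{thm:tight}
Suppose $s\to\infty$, $\log s=n^{o(1)}$, $\eps\le1/8$ and
$\log(1/\eps)=\min\{s,n\}^{o(1)}$. The optimal cost of an SQ algorithm for inverse
approximate uniform generation for $s$-term DNF formulas is
$(n^{\log s}/\eps^2)^{1\pm o(1)}$.
\end{theorem}

We also observe that the factor $s\log n$ in the number of examples is necessary,
and that the factor $\log(1/\eps)$ in the number of terms is nearly optimal under
a standard complexity assumption.

\medskip
\noindent{\bf Structure of this paper.} Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:general} reduces the problem to constructing a \emph{term
finder}. Section~\ref{sec:dnf} constructs one and proves the main theorem, and
Section~\ref{sec:sq} constructs one from statistical queries. The lower bounds are
in Section~\ref{sec:lower} and open problems are in Section~\ref{sec:conc}.

\section{Preliminaries and Useful Tools}\label{sec:prelim}

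\subsection{Notation and definitions.}

We identify a term with the subcube of $\cube$ that satisfies it, and a DNF with a
union of subcubes. The target is a nonempty set $F=T_1\cup\dots\cup T_s$, with a
representation that is arbitrary but fixed. We assume $n\ge2$, $2\le s\le2^n$ and
$0<\eps,\delta\le1/2$. The notation $\widetilde O$ hides factors polylogarithmic
in $s/(\eps\delta)$, and nothing that depends on $n$.

Write $\U_B$ for the uniform distribution on a set $B$, and put
\[
N=|F|,\qquad D=\U_F,\qquad v(B)=|B|/N .
\]
Thus $v(B)-D(B)=|B\setminus F|/N\ge0$. The smallest subcube containing a set $X$
is $\hull(X)$; it fixes exactly the coordinates that are constant on $X$. An
\emph{$\eps$-sampler} for $D$ is a circuit that maps uniform random bits to a
distribution within total variation distance $\eps$ of $D$.

Let $\ent$ be the binary entropy function. We use Pinsker's inequality in the form
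$1-\ent(1/2+u)\ge2u^2$, and subadditivity of entropy in the form
\begin{equation}\label{eq:subadd}
\log|A|\le\sum_{i=1}^n\ent\bigl(\Pr_{x\sim\U_A}[x_i=1]\bigr)
\qquad(\emptyset\ne A\subseteq\cube).
\end{equation}

It will suffice to approximate $F$ by a small DNF.

\begin{fact}\label{fact:sampler}
From a $t$-term DNF $H$ with $|H\triangle F|\le(\eps/2)N$ one can construct an
$\eps$-sampler for $D$ in time $\poly(n,t,\log(1/\eps))$.
\end{fact}

\begin{proof}
We have $\dtv(\U_H,D)=1-|H\cap F|/\max\{|H|,N\}\le|H\triangle F|/N$. To sample
from $\U_H$ we use the method of Karp, Luby and Madras~\cite{KLM}. Choose a term
with probability proportional to its size, choose a uniform point in it, and
accept if no earlier term contains the point. A trial accepts with probability at
least $1/t$, and an accepted point is uniform on $H$. Using $O(t\log(1/\eps))$
trials, with probabilities rounded to $O(\log(t/\eps))$ bits, adds error at most
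$\eps/2$.
\end{proof}

\subsection{Estimates and statistical queries.}

For $m\ge1$, an \emph{estimate of precision $m$} for $p\in[0,1]$ is a number
$\widehat p$ with
\[
|\widehat p-p|\le\max\bigl\{1/m,\ \sqrt{p(1-p)/m}\bigr\}.
\]
If $\beta,g\in(0,1]$ and $m\ge1/(\beta^2g)$, such an estimate satisfies
\begin{equation}\label{eq:est}
|\widehat p-p|\le\beta(p+g).
\end{equation}
Bernstein's inequality and a union bound give the following.

\begin{fact}\label{fact:bern}
For $L$ events fixed in advance, their frequencies in a single sample of size
$O(m\log(2L/\delta))$ are all estimates of precision $m$ with probability at least
$1-\delta$.
\end{fact}

An \emph{SQ algorithm}~\cite{Kea} sees no examples. It adaptively submits pairs
$(\phi,m)$ with $\phi:\cube\to[0,1]$, and receives an arbitrary estimate of
precision $m$ for $\E_D\phi$. This is the oracle $\mathrm{VSTAT}(m)$ of Feldman et
al.~\cite{FGRVX}. The \emph{cost} of the algorithm is the worst-case sum of the
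precisions $m$ of its queries.

\section{A general technique for unions of simple sets}\label{sec:general}

In this section $T_1,\dots,T_s$ may come from any family of nonempty sets, called
\emph{blocks}, for which membership, counting and uniform generation take
$\poly(n)$ time. Subcubes are the case we need. The densifier of~\cite{DDS} must
capture almost all of $F$ in one call. We replace it by a procedure that only has
to list the blocks that are prominent in the part of $F$ not yet covered.

\begin{definition}\label{def:finder}
A \emph{term finder} has access to $D$, takes a union of blocks $H$ and parameters
$\theta,\delta'\in(0,1]$, and outputs a list $\cL$ of blocks. If
$D(F\setminus H)\le2s\theta$, then with probability at least $1-\delta'$ the list
must contain every $T_j$ with $D(T_j\setminus H)\ge\theta$.
\end{definition}

Throughout, let
\[
K=\lceil\log(4s/\eps)\rceil,\qquad \xi=\frac{\eps}{2000K},\qquad
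\delta'=\frac{\delta}{3(K+1)}.
\]

\begin{theorem}[General Upper Bound]\label{thm:general}
Given a term finder, Algorithm {\tt Cover} below outputs, with probability at
least $1-\delta$, a union $H$ of $O(s\log(1/\eps))$ blocks with
$|H\triangle F|\le(\eps/2)N$.

It calls the finder at most $K+1$ times, always with $\theta\ge\eps/(8s)$ and a
union of $O(s\log(1/\eps))$ blocks. For each block $C$ returned by a call with
threshold $\theta$, it makes at most one estimate under $D$ and at most two under
$\U_C$, each of precision
\begin{equation}\label{eq:m}
m(\theta)=O\bigl(K^2\eps^{-2}\min\{s,\ s^2\theta\}\bigr).
\end{equation}
The estimates under $D$ that belong to one call can share a single sample.
\end{theorem}

\subsection{Intuition and the algorithm.}

Once $N$ is known approximately, we can test whether a set $B$ lies almost inside
$F$ by comparing $v(B)$ with $D(B)$. We use this test in a greedy covering
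algorithm with geometrically decreasing thresholds, a standard device (see
e.g.~\cite{BV}). The test is applied only to the part of a block that was
uncovered at the start of the current phase. When little remains uncovered, a
crude test suffices. This accounts for the factor $\theta$ in~\eqref{eq:m}, which
will cancel a factor $1/\theta$ in the length of the list.

\begin{framed}
\noindent Algorithm {\tt Cover}$(s,\eps,\delta)$:
\begin{enumerate}
\item Call the finder on $(\emptyset,1/s,\delta')$. For each listed $C$ obtain an
estimate $\widehat D(C)$ of precision $16s/\xi^2$. Set
$\widehat N=\min\{|C|/\widehat D(C):\widehat D(C)\ge1/(2s)\}$.

\item Set $H=\emptyset$. For $g=1,\frac12,\dots,2^{-(K-1)}$ run the following
phase.
\begin{enumerate}
\item Set $H_0=H$, $\eta=\min\{1,sg\}$, $\beta=\xi/\eta$ and $m=2/(\beta^2g)$.
Call the finder on $(H_0,g/2,\delta')$.
\item Go through the listed blocks $C$ with $|C|\le2\widehat N$ in any order. Put
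$B=C\setminus H_0$ and $B'=C\setminus H$. Obtain an estimate $\widehat D(B)$ of
precision $m$. Estimate $\U_C(B)$ and $\U_C(B')$ with precision $m$ from fresh
random points of $C$, and multiply by $|C|/\widehat N$ to get $\widehat v(B)$ and
$\widehat v(B')$. Add $C$ to $H$ if
\[
\widehat v(B)\le2g,\qquad \widehat v(B)-\widehat D(B)\le8\beta g,\qquad
\widehat v(B')\ge g/3 .
\]
\end{enumerate}
\item Output $H$.
\end{enumerate}
The algorithm aborts if the minimum in Step~1 is over the empty set, or if a phase
adds more than $4\eta/g$ blocks.
\end{framed}

For each call we allow failure probability $\delta'$ to the finder, $\delta'$ to
the estimates under $D$, and $\delta'$ to the remaining estimates. The total is
$\delta$, and in the rest of this section we assume that no failure occurs.

\subsection{Estimating the number of satisfying assignments.}

\begin{lemma}\label{lem:size}
Step 1 produces $\widehat N$ with $|N/\widehat N-1|\le\xi$.
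\end{lemma}

\begin{proof}
By~\eqref{eq:est}, $|\widehat D(C)-D(C)|\le(\xi/4)(D(C)+1/s)$. Hence a block with
$\widehat D(C)\ge1/(2s)$ has $D(C)\ge1/(3s)$, and so
$|\widehat D(C)-D(C)|\le\xi D(C)$. Since $D(C)\le|C|/N$, this gives
$1/\widehat N\le(1+\xi)/N$. The largest $T_j$ has $D(T_j)\ge1/s$. It is therefore
listed, and has $\widehat D(T_j)\ge1/(2s)$. As $D(T_j)=|T_j|/N$, we get
$1/\widehat N\ge(1-\xi)/N$.
\end{proof}

\subsection{The phases: Proof of Theorem~\ref{thm:general}.}

\begin{lemma}\label{lem:phase}
Suppose that $D(T_j\setminus H_0)\le g$ for every $j$ at the start of a phase.
Then the phase adds at most $4\eta/g$ blocks, increases $|H\setminus F|$ by at
most $96\xi N$, and ends with $D(T_j\setminus H)\le g/2$ for every $j$.
\end{lemma}

\begin{proof}
We have $D(F\setminus H_0)\le\eta\le sg$, so the hypothesis of
Definition~\ref{def:finder} holds. Since $g>\eps/(4s)$, we have
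$\xi\le\beta\le1/500$. Let $X$ be $B$ or $B'$. Applying~\eqref{eq:est} with $g/2$
in place of $g$, and using $|C|/\widehat N\le2$, we get
$|\widehat v(X)-|X|/\widehat N|\le\beta(|X|/\widehat N+g)$. Together with
Lemma~\ref{lem:size} and $D(B)\le v(B)$, this yields
\begin{equation}\label{eq:errors}
|\widehat v(X)-v(X)|\le3\beta(v(X)+g),\qquad
|\widehat D(B)-D(B)|\le\beta(v(B)+g).
\end{equation}

Suppose $C$ is added. The first test and~\eqref{eq:errors} give
$v(B')\le v(B)\le3g$. The second test then gives
\[
|B\setminus F|/N=v(B)-D(B)\le8\beta g+12\beta g+4\beta g=24\beta g .
\]
As $B'\subseteq B$, the third test gives
\[
D(B')\ge v(B')-24\beta g\ge g/3-36\beta g\ge g/4 .
\]
The sets $B'$ of the added blocks are disjoint from each other and from $H_0$. So
at most $4\eta/g$ blocks are added, and $|H\setminus F|/N$ grows by at most
$24\beta g\cdot4\eta/g=96\xi$.

Finally, suppose that $D(T_j\setminus H)>g/2$ at the end of the phase. The same
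inequality then held throughout the phase. So $C=T_j$ was listed, and it was
examined because $|T_j|\le N\le2\widehat N$. At that time $v(B)=D(B)\le g$ and
$g/2<v(B')\le g$. By~\eqref{eq:errors},
\[
\widehat v(B)\le g+6\beta g,\qquad \widehat v(B)-\widehat D(B)\le8\beta g,\qquad
\widehat v(B')\ge g/2-6\beta g .
\]
Thus $T_j$ was added, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The hypothesis of Lemma~\ref{lem:phase} is trivial for $g=1$, so by induction it
holds in every phase. At the end,
\[
|F\setminus H|/N\le s2^{-K}\le\eps/4,\qquad |H\setminus F|/N\le96K\xi<\eps/20 .
\]
The number of blocks is at most $\sum_{i<K}4\min\{2^i,s\}=O(s\log(1/\eps))$. In
the phase with $\theta=g/2$ the precision is $2\xi^{-2}\min\{1/g,s^2g\}$. This
satisfies~\eqref{eq:m} because $\min\{1/g,s^2g\}\le s$, and so does the precision
in Step~1. The sets $B=C\setminus H_0$ are determined as soon as the list is
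returned, so Fact~\ref{fact:bern} applies to them with one fresh sample.
\end{proof}

\section{DNFs}\label{sec:dnf}

We now prove the main theorem. The choice $\ell=1$ gives
Theorem~\ref{thm:informal}. The choice $\ell=\log s$ lowers the leading factor of
the running time to $(n/\log s)^{\log s}$, which matters when $s$ is large.

\begin{theorem}\label{thm:main}
Let $1\le\ell\le\log s$. There is an algorithm which, given $s,\eps,\delta,\ell$
and independent uniform satisfying assignments of an $s$-term DNF $F$, outputs
with probability at least $1-\delta$ a DNF $H$ with $O(s\log(1/\eps))$ terms and
$|H\triangle F|\le\eps|F|$, together with an $\eps$-sampler for $\U_F$ of size
$\poly(n,s)$. Its running time and number of examples are, respectively,
\[
(n/\ell)^{\log s}\cdot\frac{\poly(n,s,\log(1/\delta))}{\eps^2}
\qquad\text{and}\qquad
\widetilde O\Bigl(\frac{s\log n}{\eps^2}+\frac{2^\ell s}{\eps}\Bigr).
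\]
\end{theorem}

\subsection{The hull of a few random points.}

\begin{lemma}\label{lem:hull}
There is an absolute constant $c\ge2$ with the following property. If
$A\subseteq\cube$ is nonempty, $r\ge1$, and $x^1,\dots,x^r$ are independent
uniform points of $A$, then
\[
\E\bigl[\dim\hull(x^1,\dots,x^r)\bigr]\ge\log|A|-cn2^{-r}.
\]
\end{lemma}

\begin{proof}
A coordinate with mean $p$ under $\U_A$ is free in the hull with probability
$1-p^r-(1-p)^r$. By~\eqref{eq:subadd} it suffices to prove
\[
\ent(p)\le1-p^r-(1-p)^r+c2^{-r}\qquad(0\le p\le1).
\]
By symmetry and continuity assume $0<p<1/2$, so that $p^r\le2^{-r}$. Put $q=1-p$
and define the real number $\rho>0$ by $q^\rho=1-\ent(p)$. We must show that
$q^r-q^\rho\le O(2^{-r})$, with an absolute constant, and we may assume $r<\rho$.

Suppose $p\ge1/4$, and write $q=(1+u)/2$ with $0<u\le1/2$. By Pinsker's
inequality, $(3/4)^\rho\ge q^\rho\ge u^2/2$. Hence $\rho=O(\log(2/u))$ and
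$u\rho=O(1)$. Therefore $q^r=2^{-r}(1+u)^r\le2^{-r}e^{u\rho}=O(2^{-r})$.

Suppose $p<1/4$. Then $\ent(p)\le0.82$ and $\ent(p)\le p\log(e/p)$, so
\[
\rho=\frac{-\ln(1-\ent(p))}{-\ln q}\le\frac{\ent(p)+O(\ent(p)^2)}{p}
\le\log(1/p)+O(1).
\]
For $x\ge0$ the derivative of $q^x$ is at most $\ln(1/q)\le2p$ in absolute value.
Therefore $q^r-q^\rho\le2p(\rho-r)\le2p\,2^{\rho-r}=O(2^{-r})$.
\end{proof}

The lemma makes no claim that the hull contains much of $A$. Its size alone is
useful, for the following reason. Let $C\subseteq T$ be subcubes, and let $S$ be
the set of coordinates fixed by $C$ but not by $T$. Flipping the coordinates in
$S$ maps $C$ to a subcube $C'$, which we call the \emph{face of $T$ opposite to
$C$}. A point of $C'$ violates exactly those literals of $C$ that are indexed by
$S$. Hence
\begin{equation}\label{eq:opp}
C'\subseteq T,\qquad |C'|=|C|,\qquad
\hull(C\cup\{y\})=T\ \text{ for every }y\in C'.
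\end{equation}

\subsection{A term finder for DNFs.}

\begin{framed}
\noindent Algorithm {\tt Find}$(H,\theta,\delta')$:

\smallskip\noindent
Set $r=\lceil\log(cn/\ell)\rceil$ and $\lambda=\log(1/\theta)+\ell+1$.
\begin{enumerate}
\item Repeat $\lceil3\lambda\ln(2s/\delta')\rceil$ times: draw
$\lceil8r/\theta\rceil$ examples and keep those outside $H$. If at most $72sr$ are
kept, record the hull of every choice of $r$ of them as a \emph{seed}.
\item Draw $\lceil2^{\ell+1}\theta^{-1}\ln(2s/\delta')\rceil$ fresh examples $y$.
\item Output $\hull(C\cup\{y\})$ for every seed $C$ and every such $y$.
\end{enumerate}
\end{framed}

The examples of Step~2 are not filtered by $H$, since the opposite face that we
wish to hit may already be covered.

\begin{lemma}\label{lem:find}
Algorithm {\tt Find} is a term finder.
\end{lemma}

\begin{proof}
Assume $D(F\setminus H)\le2s\theta$. Fix $T=T_j$ such that $A=T\setminus H$ has
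$D(A)\ge\theta$, and consider one repetition of Step~1. The expected number of
examples kept is at most $18sr$, so more than $72sr$ are kept with probability at
most $1/4$. The expected number in $A$ is at least $8r$, so by the Chernoff bound
fewer than $r$ lie in $A$ with probability at most $1/e$. With probability at
least $1/3$, neither event occurs.

Condition on which draws lie in $A$ and which lie in $H$, and suppose that neither
event occurs. The first $r$ draws in $A$ are then independent and uniform on $A$.
Their hull $C$ is a seed, and $C\subseteq T$. Put
\[
Z=\dim C-(\log|A|-\ell-1).
\]
Since $cn2^{-r}\le\ell$, Lemma~\ref{lem:hull} gives $\E Z\ge1$. Since
$|C|\le N\le|A|/\theta$, we always have $Z\le\lambda$. Hence
$\Pr[Z>0]\ge1/\lambda$. When $Z>0$ we have $D(C)=|C|/N\ge2^{-\ell-1}\theta$.

Each repetition thus produces such a seed with probability at least
$1/(3\lambda)$, and all repetitions fail with probability at most $\delta'/(2s)$.
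Given such a seed, its opposite face in $T$ also has probability at least
$2^{-\ell-1}\theta$ under $D$. Step~2 misses that face with probability at most
$\delta'/(2s)$. If it does not, $T$ is output by~\eqref{eq:opp}. A union bound over
$j$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}

We may assume $\eps\ge2^{-n-1}$ when constructing $H$, since that accuracy already
forces $H=F$. (For smaller $\eps$, only the rounding in Fact~\ref{fact:sampler}
changes, and the size of the sampler is understood to include a factor
$\mathrm{polylog}(1/\eps)$.) Thus $K$ and $\lambda$ are $O(n)$. Run {\tt Cover}
with {\tt Find}. Correctness and the size bounds follow from
Theorem~\ref{thm:general}, Lemma~\ref{lem:find} and Fact~\ref{fact:sampler}.

One repetition in {\tt Find} records at most $\binom{72sr}{r}\le(200s)^r$ seeds.
Since $r\le\log(n/\ell)+O(1)$ and $s^{\log(n/\ell)}=(n/\ell)^{\log s}$, both the
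length of the list and the running time of {\tt Find} are at most $\Gamma/\theta$,
where
\[
\Gamma=(n/\ell)^{\log s}\cdot\poly(n,s,\log(1/\delta)).
\]
By~\eqref{eq:m}, $|\cL|\,m(\theta)=O(\Gamma K^2s^2/\eps^2)$. Each estimate
evaluates its event on $O(m(\theta)\log(4|\cL|/\delta'))$ points, in time
$\poly(n,s)$ per point. Summing over the $K+1$ calls gives the running time.

As $\theta\ge\eps/(8s)$, a call to {\tt Find} draws
$\widetilde O((\log n+2^\ell)s/\eps)$ examples. We have
$\log|\cL|=\widetilde O(\log n)$. So by~\eqref{eq:m} and Fact~\ref{fact:bern}, the
estimates under $D$ for one call need $\widetilde O(s\log n/\eps^2)$ examples.
Summing over the calls gives the number of examples. \qed

\subsection{Learning DNF under the uniform distribution.}

The next reduction is the one in~\cite{DDS}, with the accuracy rescaled so that no
further power of $1/\eps$ is lost.

\begin{corollary}\label{cor:pac}
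From uniform labeled examples, $s$-term DNF formulas can be learned to error
$\eps$ with confidence $1-\delta$ in time
$n^{\log s}\poly(n,s,\log(1/\delta))/\eps^2$, using $\widetilde O(s\log n/\eps^2)$
examples and a hypothesis with $O(s\log(1/\eps))$ terms.
\end{corollary}

\begin{proof}
Estimate $p=|F|/2^n$ with precision $64/\eps$, so that
$|\widehat p-p|\le p/4+\eps/16$. If $\widehat p\le\eps/2$, then $p\le\eps$ and we
output the empty DNF. Otherwise $\widehat p/2\le p\le2\widehat p$, and we apply
Theorem~\ref{thm:main} to the positive examples with $\ell=1$ and accuracy
$\eps'=\eps/(4\widehat p)$. The error is at most $\eps'p\le\eps$. Collecting
positive examples costs a factor $O(1/p)$, and $1/(p\,\eps'^2)=O(1/\eps^2)$.
\end{proof}

\section{A statistical query algorithm for DNFs}\label{sec:sq}

\begin{theorem}\label{thm:sq}
For every fixed $\gamma>0$, the output of Theorem~\ref{thm:main} can be produced by
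an SQ algorithm of cost
\[
n^{(1+\gamma)\log s+O(1)}\cdot(\log(s/\eps))^{O_\gamma(\log s)}\cdot\eps^{-2-\gamma}.
\]
\end{theorem}

Outside the finder, {\tt Cover} uses $D$ only through estimates. So we need only an
SQ term finder. We obtain seeds by conditioning on $O(\log s)$ literals, in the
spirit of~\cite{EH,CM}, and we locate opposite faces by a prefix search of the kind
used in~\cite{KM}.

\subsection{Finding a seed.}

Assume $\gamma\le1$, and choose a constant $\kappa\in(0,1/100)$ so small that both
$-\log(1/2+5\kappa)$ and $1-\ent(6\kappa)$ are at least $1/(1+\gamma)$. Given $H$
and $\theta$, let $R=F\setminus H$ and
\[
t=\Bigl\lceil\frac{\log(2s)}{\log(1+\kappa)}\Bigr\rceil,\qquad
\theta_1=\kappa^t\theta,\qquad \theta_2=\theta_1^{1+\gamma},\qquad
W=\lceil\kappa^{-2}\log(1/\theta_1)\rceil .
\]

For a conjunction $P$, let $\nu_P=\U_{R\cap P}$. Estimate $D(R\cap P)$ and the $n$
numbers $D(R\cap P\cap\{x_i=1\})$ with precision $100/(\kappa^2\theta_1)$, and take
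ratios. This gives for each $i$ a literal $z_i\in\{x_i,\neg x_i\}$ and an estimate
$a_i\in[1/2,1]$ of $\nu_P(z_i)$. If $D(R\cap P)\ge\theta_1$, then
$|a_i-\nu_P(z_i)|\le\kappa$ by~\eqref{eq:est}. Otherwise the values may be
arbitrary. Call coordinate $i$
\[
\text{\emph{balanced} if }a_i\le\tfrac12+4\kappa,\qquad
\text{\emph{frozen} if }a_i\ge1-2\kappa,\qquad
\text{\emph{tilted} otherwise.}
\]
Let $I_P$ consist of the first $W$ tilted coordinates, or all of them if there are
fewer. The seed $C_P$ is the conjunction of the literals $z_i$ over the frozen
coordinates.

A \emph{wide step} from $P$ appends any literal. A \emph{narrow step} appends a
literal on a coordinate in $I_P$. Starting from the empty conjunction, we explore
all sequences of at most $t$ steps of which at most $(1+\gamma)\log(2s)$ are wide.
For $\theta\ge\eps/(8s)$, the number of conjunctions visited is at most
\begin{equation}\label{eq:nodes}
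M=(t+1)(4W)^t(2n)^{(1+\gamma)\log(2s)}
\le n^{(1+\gamma)\log(2s)}(\log(s/\eps))^{O_\gamma(\log s)}.
\end{equation}

\begin{lemma}\label{lem:seed}
Suppose $D(R)\le2s\theta$, and let $T=T_j$ satisfy $D(T\setminus H)\ge\theta$. Then
some visited $P$ has $C_P\subseteq T$ and $D(C_P)\ge\theta_2$.
\end{lemma}

\begin{proof}
Put $A=T\setminus H$, $\alpha_P=\U_{A\cap P}$ and $q_P=|A\cap P|/|R\cap P|$.
Initially $q_P\ge1/(2s)$. Appending a literal $z$ multiplies $q_P$ by the
\emph{gain} $\alpha_P(z)/\nu_P(z)$ and multiplies $D(A\cap P)$ by $\alpha_P(z)$.
Consider the path that applies any one of the following rules for as long as one is
available.
\begin{enumerate}
\item[(a)] If a literal $z$ of $T$ has $\nu_P(z)\le1/2+5\kappa$, append it by a
wide step. The gain is at least $1/(1/2+5\kappa)$.
\item[(b)] If $i$ is frozen and $\alpha_P(\neg z_i)\ge6\kappa$, append $\neg z_i$
by a wide step. As $\nu_P(\neg z_i)\le3\kappa$, the gain is at least $2$.
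\item[(c)] If $T$ has a literal $z$ on a coordinate in $I_P$, append it by a narrow
step. As $\nu_P(z)\le1-\kappa$, the gain is at least $1+\kappa$.
\item[(d)] If $i\in I_P$ and $|\alpha_P(z_i)-1/2|\le\kappa$, append $\neg z_i$ by a
narrow step. The gain is at least $(1/2-\kappa)/(1/2-3\kappa)\ge1+\kappa$.
\end{enumerate}
Every step has gain at least $1+\kappa$ and has $\alpha_P(z)\ge\kappa$. Since
$q_P\le1$, induction along the path shows that it has at most $t$ steps and that
$D(A\cap P)\ge\theta_1$ throughout. In particular the estimates used in the rules
are accurate. Wide steps have gain at least $1/(1/2+5\kappa)$, so there are at most
$(1+\gamma)\log(2s)$ of them. The last conjunction $P$ of the path is therefore
visited.

By~\eqref{eq:subadd} applied to $A\cap P\subseteq T$,
\begin{equation}\label{eq:def}
\sum_{i\text{ free in }T}\bigl(1-\ent(\alpha_P(z_i))\bigr)
\le\log\frac{|T|}{|A\cap P|}\le\log\frac{D(T)}{\theta_1}.
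\end{equation}
Since (c) and (d) do not apply, each $i\in I_P$ is free in $T$ and contributes at
least $2\kappa^2$ to~\eqref{eq:def}. Hence $|I_P|<W$. So $I_P$ contains all tilted
coordinates, and $T$ fixes none of them. Since (a) does not apply, $T$ fixes no
balanced coordinate, and contains no $\neg z_i$ with $i$ frozen. Thus
$C_P\subseteq T$.

Since (b) does not apply, each frozen coordinate that is free in $T$ contributes at
least $1-\ent(6\kappa)\ge1/(1+\gamma)$ to~\eqref{eq:def}. There are thus at most
$(1+\gamma)\log(D(T)/\theta_1)$ such coordinates, and
\[
D(C_P)\ge D(T)\bigl(\theta_1/D(T)\bigr)^{1+\gamma}\ge\theta_2 . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sq}.}

For each seed $C$, we search for all assignments to the coordinates fixed by $C$
that have probability at least $\theta_2$ under $D$. Extend partial assignments one
coordinate at a time, estimate their probabilities with precision $64/\theta_2$,
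and keep those with estimate at least $\theta_2/2$. By~\eqref{eq:est}, all those of
probability at least $\theta_2$ survive, and none of probability below $\theta_2/4$
does. At most $4/\theta_2$ survive at each level, so the search costs
$O(n/\theta_2^2)$. Each surviving full assignment defines a translate $C'$ of $C$,
and we output $\hull(C\cup C')$. By Lemma~\ref{lem:seed} and~\eqref{eq:opp}, this
is a term finder.

We have $1/\theta_2\le s^{O_\gamma(1)}\theta^{-1-\gamma}$ and
$\theta\ge\eps/(8s)$. So one call costs at most
$Mn\,s^{O_\gamma(1)}\eps^{-2-2\gamma}$, and returns at most $4M/\theta_2$ subcubes.
By~\eqref{eq:m}, the estimates that {\tt Cover} makes for these subcubes cost at
most $MK^2s^{O_\gamma(1)}\eps^{-2-\gamma}$. Sum over the $K+1$ calls,
use~\eqref{eq:nodes}, and replace $\gamma$ by $\gamma/2$. \qed

\section{Negative results}\label{sec:lower}

\subsection{Statistical query lower bounds.}

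Our hard targets are disjunctions of $k$ parities, each on $d$ variables. The case
$k=1$ is the classical lower bound of Blum et al.~\cite{BFJKMR}, and the
second-moment method is standard~\cite{BFJKMR,FGRVX}. Taking $k$ close to
$\log(1/\eps)$ shows that the cost of finding the relevant variables and the cost
of achieving accuracy $\eps$ multiply.

\begin{theorem}\label{thm:lower}
Let $k,d\ge1$ be integers with $kd\le n/2$, and let $\eps\le2^{-k-2}$. Suppose an
SQ algorithm, for every satisfiable DNF with $k2^{d-1}$ terms, outputs with
probability at least $2/3$ a description, in any form, of a distribution
$\eps$-close to $D$.
\begin{enumerate}
\item[(i)] Its cost is at least $4^k\binom nd/(48k)$.
\item[(ii)] Let $d=1$, $0\le j<k$ and $b=\sum_{i\le j}\binom ki$. If every query
has precision at most $4^k/(32b)$, the algorithm makes at least $(n/k)^{j+1}/6$
queries.
\end{enumerate}
\end{theorem}

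\begin{proof}
Write $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ and let $\U$ be uniform on $\cube$.
Choose uniformly random disjoint $d$-sets $S_1,\dots,S_k\subseteq[n]$ and
independent uniform signs $\sigma_1,\dots,\sigma_k$. Let
\[
Q=\{x:\chi_{S_i}(x)=\sigma_i\text{ for all }i\},\qquad F=\cube\setminus Q,\qquad
q=\U(Q)=2^{-k}.
\]
Then $F$ is a DNF with $k2^{d-1}$ terms. Two distinct affine subspaces of equal
dimension share at most half of their points. So distinct targets are at distance
at least $q/(2(1-q))>2\eps$. Any particular target is chosen with probability at
most $1/2$. Hence a distribution that is independent of the target is $\eps$-close
to it with probability at most $1/2$.

Fix the coins of the algorithm. Consider the \emph{reference run}, in which each
query $\phi$ is answered by $p=\E_\U\phi$; stop it if it would exceed the
algorithm's bound on cost or on queries. This run is independent of the target. An
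oracle may give these answers for as long as they are valid estimates.
Consequently some answer in the reference run must be invalid with probability at
least $2/3-1/2=1/6$, over the coins and the target.

Fix a query $(\phi,m)$ of the reference run. Put $p'=\E_D\phi$, $\Delta=p'-p$ and
$V=p(1-p)$. If $V=0$ then $\phi$ is constant and the answer is valid, so assume
$V>0$. If the answer is invalid, then $|\Delta|>1/m$ and $m\Delta^2>p'(1-p')$,
whence
\begin{equation}\label{eq:invalid}
V\le p'(1-p')+|\Delta|<2m\Delta^2 .
\end{equation}
For $J\subseteq[k]$ let $S_J=\bigcup_{i\in J}S_i$ and
$\sigma_J=\prod_{i\in J}\sigma_i$, and write $\widehat\phi(S)=\E_\U[\phi\chi_S]$.
The indicator of $Q$ is $q\sum_J\sigma_J\chi_{S_J}$, so
\[
\Delta=-\frac q{1-q}\sum_{J\ne\emptyset}\sigma_J\widehat\phi(S_J).
\]
The products $\sigma_J$ are orthonormal, and $S_J$ is a uniform set of size $|J|d$.
Also $\sum_{S\ne\emptyset}\widehat\phi(S)^2\le V$ by Parseval's identity. Hence for
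$0\le j<k$,
\begin{equation}\label{eq:second}
\E\Bigl(\sum_{|J|>j}\sigma_J\widehat\phi(S_J)\Bigr)^2
=\sum_{i=j+1}^k\frac{\binom ki}{\binom n{id}}\sum_{|S|=id}\widehat\phi(S)^2
\le V\max_{j<i\le k}\frac{\binom ki}{\binom n{id}} .
\end{equation}
The last ratio is nonincreasing in $i$. Indeed, for $i<k$ the condition
$kd\le n/2$ gives
\[
\frac{\binom n{(i+1)d}}{\binom n{id}}\ge\frac{n-id}{id+1}\ge\frac{k-i}{i+1}
=\frac{\binom k{i+1}}{\binom ki}.
\]

For (i), take $j=0$ in~\eqref{eq:second} to get $\E\Delta^2\le4q^2Vk/\binom nd$.
By~\eqref{eq:invalid} and Markov's inequality, the answer is invalid with
probability at most $8mq^2k/\binom nd$. Summing over the queries proves (i).

For (ii), the Cauchy--Schwarz inequality bounds the sum over $1\le|J|\le j$ by
$\sqrt{bV}$ in absolute value. By~\eqref{eq:second}, the sum over $|J|>j$ exceeds
$\sqrt V$ in absolute value with probability at most $(k/n)^{j+1}$. Outside this
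event $\Delta^2\le16q^2bV\le V/(2m)$, so the answer is valid by~\eqref{eq:invalid}.
Summing over the queries proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Take $k=\lfloor\log(1/(4\eps))\rfloor$ and $d=\lfloor\log(s/k)\rfloor+1$. Then
$k2^{d-1}\le s$, $d=(1\pm o(1))\log s$, $kd=n^{o(1)}$ and $4^k\ge1/(64\eps^2)$.
Since $\binom nd\ge(n/d)^d$, Theorem~\ref{thm:lower}(i) gives the lower bound. Since
$\log(s/\eps)=n^{o(1)}$ and $s\to\infty$, the cost in Theorem~\ref{thm:sq} is at
most $(n^{\log s}/\eps^2)^{1+\gamma+o(1)}$ for every fixed $\gamma>0$.
\end{proof}

Two other choices of parameters are informative. First, take $k=1$ and
$d=\lfloor\log s\rfloor+1$. For every $s<2^{n/2-1}$, part (i) gives cost
$\Omega((n/\log s)^{\log s}/s)$. At constant $\eps\le1/8$, this is within a factor
$\poly(n,s)$ of the running time of Theorem~\ref{thm:main} with $\ell=\log s$.

Second, take $s=k=\lfloor\log(1/(4\eps))\rfloor$ and let $j$ be a small constant
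fraction of $k$. For fixed $\gamma>0$ and small $\eps$, part (ii) shows that an SQ
algorithm limited to precision $\eps^{-2+\gamma}$ needs
$(n/k)^{\Omega(\log(1/\eps))}$ queries. So reducing the power of $1/\eps$ below $2$
brings $\eps$ back into the exponent of $n$. A related quadratic barrier, for
halfspaces with label noise, appears in~\cite{DDKWZ}.

\subsection{The number of examples and the number of terms.}

\begin{proposition}
Let $n$ be large, $2\le s\le2^{n/2}$ and $\eps<1/16$. Any algorithm that solves
inverse approximate uniform generation for $s$-term DNF with probability $2/3$ uses
$\Omega(s\log n)$ examples.
\end{proposition}

\begin{proof}
We may assume $s=2^a$. Write a point as $(z,y)$ with $z\in\{0,1\}^a$. For a map
$\pi:\{0,1\}^a\to[n-a]$, the set $F_\pi=\{(z,y):y_{\pi(z)}=1\}$ is an $s$-term DNF.
By the Gilbert--Varshamov bound there are $n^{\Omega(s)}$ maps, any two of which
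differ on at least $s/4$ inputs. The corresponding distributions are at pairwise
distance at least $1/8$, so the algorithm identifies $\pi$ among them. Each has
relative entropy one bit with respect to $\U$, so each example carries at most one
bit of information about $\pi$. Fano's inequality completes the proof.
\end{proof}

Khot and Saket~\cite{KS} prove that, for every $\gamma>0$, approximating the
minimum number of terms of an $n$-variable function within a factor $n^{1-\gamma}$,
given its truth table, is NP-hard under quasipolynomial-time reductions. With
$\eps=2^{-n-1}$ and $\ell=\log s$, the algorithm of Theorem~\ref{thm:main} runs in
time $2^{O(n)}$ and outputs a DNF equal to $F$. A truth table lets us generate
examples, try every $s$, and check the results. Hence the bound $O(s\log(1/\eps))$
in Theorem~\ref{thm:main} cannot be replaced by $O(s\log^{1-\gamma}(1/\eps))$
unless NP has randomized quasipolynomial-time algorithms.

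\section{Conclusion and future work}\label{sec:conc}

High accuracy costs only a quadratic factor in inverse approximate uniform
generation for DNF, and the quasipolynomial part of the running time is that of
exhaustive search over sets of $\log s$ variables. Our lower bounds on computation
apply only to SQ algorithms. Improving the exponent of Theorem~\ref{thm:main} to
$o(\log s)$ would, as in Corollary~\ref{cor:pac}, learn $k$-juntas in time
$n^{o(k)}$. We do not know a comparable consequence for an algorithm that outputs
only a sampler.

Two further questions seem natural. The lower bound of Theorem~\ref{thm:lower}(i)
has exponent about $\log s-\log\log(1/\eps)$, so the exact tradeoff remains open
when $\log(1/\eps)\ge s^{\Omega(1)}$. It would also be interesting to construct
term finders for richer blocks. Unions of halfspaces are an appealing case, as they
contain both classes treated by the main algorithms of~\cite{DDS}.

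\end{document}
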